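\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\oD{\overline D}
\newcommand\PW{\mathrm{PW}}
\newcommand\dist{\mathrm{dist}}
\newcommand\diam{\mathrm{diam}}

\begin{document}

\begin{center}
{\bf\LARGE Bulk universality for orthogonal polynomials\\[1mm] on arbitrary convex domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{6mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{1mm}
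We find the pointwise asymptotics of the Christoffel function, and the scaling limit of the
Christoffel--Darboux kernel, at every point of every bounded convex domain in $\R^d$.
The limit is a Paley--Wiener kernel. Its spectrum is the polar of the set of velocities of inscribed
ellipses through the point. The convergence is uniform over all convex domains and all points whose
relative distance to the boundary is large compared to $n^{-2}$, where $n$ is the degree.
At a fixed point the result extends to regular measures. The proof adapts the stationary disc argument
of Forstneri\v c and Kalaj. It also shows that the Bernstein inequality given by inscribed ellipses is
asymptotically sharp on every convex domain, which disproves a conjecture of R\'ev\'esz and Sarantopoulos.

\vspace*{2mm}
\noindent{\bf Keywords}\hspace*{1mm} Christoffel function, universality, convex domain,
stationary disc, Bernstein inequality

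\vspace*{1mm}
\noindent{\bf MSC (2020):}\hspace*{1mm} Primary: 42C05; Secondary: 32U35, 41A17, 41A63, 52A20

\vspace*{1mm}
}
\end{quote}

\section{Introduction}\label{sec:intro}

This paper determines the local behaviour of orthogonal polynomials of high degree on an arbitrary
bounded convex domain $D\subset\R^d$; see Theorem \ref{th:univ}. Let $\Pcal_n$ be the space of complex
polynomials of total degree at most $n$, and let $K_n(x,y)$ be its reproducing kernel in $L^2(D)$. Then
\begin{equation}\label{eq:extremal}
	K_n(x,x)=\max\Big\{|p(x)|^2 : p\in\Pcal_n,\ \int_D|p|^2\,dy=1\Big\},
\end{equation}
and the reciprocal of this number is the {\em Christoffel function} of $D$.
The shape of the answer is already visible in a special case which needs no further notation.

\begin{theorem}\label{th:sym}
Let $D=-D$ be a bounded convex domain in $\R^d$ with polar body $D^\circ$. Then
\[
	\lim_{n\to\infty}\frac1{n^d}\,K_n\Big(\frac un,\frac{u'}n\Big)
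	=\frac1{(2\pi)^d}\int_{D^\circ}e^{i\xi\cdot(u-u')}\,d\xi,
\]
locally uniformly in $u,u'\in\R^d$.
\end{theorem}

For $D=(-1,1)$ this is the sine kernel limit for Legendre polynomials.
In one variable such limits are known in great generality, by the work of M\'at\'e, Nevai and Totik
\cite{MNT} and Totik \cite{Totik} on the diagonal, and of Lubinsky \cite{Lub08,Lub09} off the diagonal.

Much less is known in several variables. Explicit formulas give the asymptotics on the ball, the cube and
the simplex; see Bos \cite{Bos}, Xu \cite{Xu95,Xu96} and Kro\'o and Lubinsky \cite{KL}.
The last of these papers shows that the limits can be transferred from one regular measure to another
with the same support. This leaves the problem of finding them for a single measure on a given domain.
In general, the measures $K_n(x,x)\,dx/\dim\Pcal_n$ converge weakly to the pluripotential equilibrium
measure, by Berman, Boucksom and Witt Nystr\"om \cite{BBW}. The size of $K_n(x,x)$ up to constant factors
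was found by Berman and Ortega-Cerd\`a \cite{BO} on smooth strictly convex domains, and by Prymak
\cite{Prymak} on all planar convex domains. See \cite{AMO,LPP} for the role of these questions in
interpolation and in data analysis. To our knowledge, the pointwise limit and the scaling limit
have remained open apart from a few domains with explicit orthogonal polynomials.

The difficulty is that the limit depends on the whole of $D$, as Theorem \ref{th:sym} shows.
Comparison with a ball or a simplex inside $D$ therefore loses a constant factor.
Restricting polynomials to inscribed ellipses bounds the frequencies with which they can oscillate
near a point. The main task is to show that all the remaining frequencies occur.

We do this with the idea that Forstneri\v c and Kalaj \cite{FK} used, following Lempert \cite{Lempert},
to prove their Schwarz--Pick lemma for harmonic maps into the ball. They multiply the supporting
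half-space inequalities along the extremal curve by a positive weight. The weight is chosen so that the
integrated inequality involves only the quantity to be estimated.
We produce such weights for inscribed ellipses in any convex domain.
The weighted supporting functions turn out to be barycentric coordinates, and from them we write down
polynomials that are bounded by $1$ on $D$ and look like a prescribed plane wave near the given point.
This is Theorem \ref{th:wave}, on which everything else rests.

The results are stated in Section \ref{sec:results}. Theorem \ref{th:wave} is proved in
Section \ref{sec:wave}, a two-sided estimate valid up to the boundary in Section \ref{sec:order},
and the limit theorems in Section \ref{sec:univ}. In Section \ref{sec:Bernstein} we deduce the sharp
form of Bernstein's inequality on convex domains.

\section{The main results}\label{sec:results}

Throughout, $D$ is a bounded convex domain in $\R^d$, $d\ge1$, and $|A|$ is the volume of a set $A$.
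Let $\Lcal$ be the set of affine functions that are positive on $D$. The gradient of $\ell\in\Lcal$ is
denoted by $\ell'$. The {\em relative depth} of a point $x\in D$ is the affine invariant
\begin{equation}\label{eq:eta}
	\eta(x)=\inf_{\ell\in\Lcal}\frac{\ell(x)}{\sup_D\ell}.
\end{equation}
It satisfies $\dist(x,bD)/\diam\,D\le\eta(x)\le1/2$.

For $a,v\in\R^d$ consider the possibly degenerate ellipse
\begin{equation}\label{eq:ellipse}
	\gamma_{a,v}(t)=x+(1-\cos t)\,a+(\sin t)\,v,\qquad t\in\R,
\end{equation}
which passes through $x$ with velocity $v$. We call it {\em inscribed} if it lies in $\oD$. Set
\begin{align*}
	E_x&=\{v\in\R^d:\gamma_{a,v}\text{ is inscribed for some }a\in\R^d\},\\
	S_x&=\{\xi\in\R^d:\xi\cdot v\le1\text{ for all }v\in E_x\}.
\end{align*}
The set $E_x$ is compact, convex and symmetric, and it contains $0$ in its interior (see Lemma \ref{lem:elem}).
It is the unit ball of the norm
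\[
	\beta(x,v)=\max_{\xi\in S_x}\xi\cdot v.
\]
Burns, Levenberg, Ma'u and R\'ev\'esz \cite{BLMR} proved that $\beta$ is the metric which Baran
\cite{Baran} defined by means of the Siciak extremal function of $\oD$. They also proved that the
equilibrium probability measure of $\oD$ has density $d!\,(2\pi)^{-d}|S_x|$ on $D$.
Our proofs do not use these two facts.

Our first result says that every vector in $S_x$ is a local frequency of a bounded polynomial.

\begin{theorem}\label{th:wave}
Given $R,\delta>0$, there is a number $L=L(d,R,\delta)$ with the following property.
If $x\in D$, $\xi\in S_x$ and $n^2\eta(x)\ge L$, then there is a polynomial $P\in\Pcal_n$ such that
$|P|\le1$ on $D$ and
\[
	\Big|P\Big(x+\frac un\Big)-e^{i\xi\cdot u}\Big|\le\delta\qquad\text{for all }u\in RE_x.
\]
\end{theorem}

The same construction gives the order of the Christoffel function with no restriction on the point.

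\begin{theorem}\label{th:order}
Let $x_*$ be the centroid of $D$. For $x\in\oD$ and $n\ge1$ set $x_n=x+(x_*-x)/(2n^2)$.
There is a constant $C$, depending only on $d$, such that
\[
	\frac1C\,\frac{n^d}{|E_{x_n}|}\ \le\ K_n(x,x)\ \le\ C\,\frac{n^d}{|E_{x_n}|}.
\]
\end{theorem}

For $d=2$ a geometric estimate of this kind is due to Prymak \cite{Prymak}. In higher dimensions the closest
work is that of Dai and Prymak \cite{DP}, who constructed fast decreasing polynomials on all convex bodies.
We need Theorem \ref{th:order} mainly as a step towards the next theorem, which is the central result of the paper.

\begin{theorem}[Bulk universality]\label{th:univ}
Given $R,\delta>0$, there is a number $L=L(d,R,\delta)$ such that for every bounded convex domain
$D\subset\R^d$, every $x\in D$ and every $n$ with $n^2\eta(x)\ge L$,
\begin{equation}\label{eq:univ}
	\bigg|\frac{(2\pi)^d}{n^d}\,K_n\Big(x+\frac un,\,x+\frac{u'}n\Big)
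	-\int_{S_x}e^{i\xi\cdot(u-u')}\,d\xi\bigg|\ \le\ \delta\,|S_x|
	\qquad(u,u'\in RE_x).
\end{equation}
\end{theorem}

No smoothness, strict convexity or symmetry of $D$ is assumed.
The range $n^2\eta(x)\to\infty$ cannot be enlarged; see Example \ref{ex:edge}.
Taking $u=u'=0$ and recalling that $\dim\Pcal_n\sim n^d/d!$, we obtain the following.

\begin{corollary}\label{cor:Christoffel}
The functions $K_n(x,x)/\dim\Pcal_n$ converge to the equilibrium density $d!\,(2\pi)^{-d}|S_x|$,
uniformly on compact subsets of $D$.
\end{corollary}

If $D=-D$, then $E_0=\oD$. Indeed, $\gamma_{0,v}$ is inscribed for every $v\in\oD$.
Conversely, if $\gamma_{a,v}$ is inscribed, then $v$ is the midpoint of the points $\gamma_{a,v}(\pi/2)$ and
$-\gamma_{a,v}(-\pi/2)$ of $\oD$. Hence $S_0=D^\circ$, and Theorem \ref{th:sym} is a special case of
Theorem \ref{th:univ}. In particular, every symmetric convex body is the spectrum of a limit kernel.

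We now pass to other measures. Let $\mu$ be a finite positive Borel measure with support $\oD$,
and let $K_n^\mu$ be the reproducing kernel of $\Pcal_n$ in $L^2(\mu)$. The measure is called {\em regular} if
$\max_{y\in\oD}K_n^\mu(y,y)^{1/n}\to1$; see \cite{KL} for sufficient conditions.

\begin{theorem}\label{th:regular}
Let $\mu$ be a regular measure with support $\oD$. Assume that $d\mu=w\,dy$ near a point $x\in D$,
where $w$ is continuous at $x$ and $w(x)>0$. Then
\[
	\lim_{n\to\infty}\frac{w(x)}{n^d}\,K_n^\mu\Big(x+\frac un,\,x+\frac{u'}n\Big)
	=\frac1{(2\pi)^d}\int_{S_x}e^{i\xi\cdot(u-u')}\,d\xi,
\]
locally uniformly in $u,u'\in\R^d$.
\end{theorem}

\section{Proof of Theorem \ref{th:wave}}\label{sec:wave}

A point lies in $\oD$ if and only if every $\ell\in\Lcal$ is nonnegative at it. With $x'=x+2a$ we have
\[
	\ell(\gamma_{a,v}(t))=\ell(x)\cos^2\tfrac t2+2(\ell'\cdot v)\cos\tfrac t2\sin\tfrac t2+\ell(x')\sin^2\tfrac t2 .
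\]
Hence $v\in E_x$ if and only if there is a point $x'\in\oD$ such that
\begin{equation}\label{eq:criterion}
	(\ell'\cdot v)^2\le\ell(x)\,\ell(x')\qquad\text{for all }\ell\in\Lcal.
\end{equation}

\begin{lemma}\label{lem:elem}
Let $x\in D$ and $\eta=\eta(x)$.
\begin{enumerate}
\item[\rm(a)] We have $\sqrt{\eta/2}\,(\oD-x)\subset E_x$ and $\sqrt\eta\,E_x\subset\oD-x$.
\item[\rm(b)] If $y\in x+s(\oD-x)$ with $0\le s<1$, then $E_y\supset(1-s)E_x$ and $\eta(y)\ge(1-s)\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\oD$ and $x'=(x+y)/2$. The number $|\ell(y)-\ell(x)|$ is at most $\sup_D\ell\le\ell(x)/\eta$,
and also at most $2\ell(x')$. Multiplying these bounds gives \eqref{eq:criterion} for
$v=\sqrt{\eta/2}\,(y-x)$. If $v\in E_x$, then \eqref{eq:criterion} gives
$\sqrt\eta\,|\ell'\cdot v|\le\ell(x)$, so $x+\sqrt\eta\,v\in\oD$. This proves (a).

In (b), write $y=(1-s)x+sz$ with $z\in\oD$. If $\gamma$ is an inscribed ellipse through $x$, then
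$(1-s)\gamma+sz$ is one through $y$. Moreover, $\ell(y)\ge(1-s)\ell(x)$ for $\ell\in\Lcal$.
\end{proof}

Summing \eqref{eq:criterion} over functions $\ell_1,\dots,\ell_m\in\Lcal$ with $\sum_j\ell_j\equiv1$ gives
\begin{equation}\label{eq:Fisher}
	\sum_{j=1}^m\frac{(\ell_j'\cdot v)^2}{\ell_j(x)}\le\beta(x,v)^2,\qquad v\in\R^d.
\end{equation}

The next lemma provides the weights. It writes the inequality $1+\xi\cdot v\ge0$ as a positive combination
of supporting half-space inequalities, in which the free parameter $a$ cancels. See Remark \ref{rem:stationary}
for its relation to \cite{FK}.

\begin{lemma}\label{lem:dual}
For every $\xi\in S_x$ there are at most $2d+1$ functions $\lambda_j\in\Lcal$ and angles $t_j\in\R$ such that
\begin{equation}\label{eq:certificate}
	\sum_j\lambda_j\big(\gamma_{a,v}(t_j)\big)=1+\xi\cdot v\qquad\text{for all }a,v\in\R^d.
\end{equation}
Furthermore, there are at most $2d+1$ functions $h_j\in\Lcal$ and real numbers $\vartheta_j$ with
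\begin{equation}\label{eq:exact}
	\sum_jh_j\equiv1,\qquad\sum_j\vartheta_jh_j'=\xi,\qquad\sum_j\vartheta_j^2h_j(x)\le1.
\end{equation}
\end{lemma}

\begin{proof}
Since $x$ is an interior point, the set
\[
	Z=\big\{\big((1-\cos t)\ell',\,(\sin t)\ell'\big):\ell\in\Lcal,\ \ell(x)=1,\ t\in\R\big\}\subset\R^{2d}
\]
is compact, and it contains $0$. The ellipse $\gamma_{a,v}$ is inscribed if and only if
$z\cdot(a,v)\ge-1$ for all $z\in Z$. Every such pair $(a,v)$ satisfies $(0,\xi)\cdot(a,v)\ge-1$.
By the bipolar theorem, $(0,\xi)$ lies in the convex hull of $Z$. By Carath\'eodory's theorem, it is a convex
combination of at most $2d+1$ points of $Z$. Absorbing the coefficients into the affine functions, we get
\begin{equation}\label{eq:moments}
	\sum_j\lambda_j(x)=1,\qquad\sum_j(1-\cos t_j)\lambda_j'=0,\qquad\sum_j(\sin t_j)\lambda_j'=\xi.
\end{equation}
These identities are equivalent to \eqref{eq:certificate}.

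If $\xi=0$, then \eqref{eq:exact} holds with $h_1\equiv1$ and $\vartheta_1=0$. Let $\xi\ne0$.
By \eqref{eq:moments} the affine function $\sum_j(1-\cos t_j)\lambda_j$ is a constant $\kappa$,
and $\kappa>0$ because some $\sin t_j$ is nonzero. For the indices with $\cos t_j\ne1$ put
\[
	h_j=\frac{1-\cos t_j}{\kappa}\,\lambda_j,\qquad\vartheta_j=\frac{\kappa\sin t_j}{1-\cos t_j}.
\]
The two identities in \eqref{eq:exact} are immediate. Finally,
\[
	\sum_j\vartheta_j^2h_j(x)\le\kappa\sum_j(1+\cos t_j)\lambda_j(x)=\kappa(2-\kappa)\le1.\qedhere
\]
\end{proof}

To obtain estimates that are uniform in $D$, we remove the functions $h_j$ that are very small.

\begin{lemma}\label{lem:partition}
Let $\xi\in S_x$ and $0<\epsilon\le1/2$. There are $m\le2d+2$ functions $\ell_j\in\Lcal$ and real numbers
$\theta_j$ such that
\[
	\sum_j\ell_j\equiv1,\qquad\ell_j(x)\ge\tfrac12\epsilon^2\eta(x),\qquad
	\sum_j\theta_j\ell_j(x)=0,\qquad\sum_j\theta_j^2\ell_j(x)\le1,
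\]
and such that the vector $\xi^*=\sum_j\theta_j\ell_j'$ satisfies $\xi-\xi^*\in(2d+2)\epsilon\,S_x$.
\end{lemma}

\begin{proof}
Take $h_j$ and $\vartheta_j$ from \eqref{eq:exact}, and call $j$ small if $\sup_Dh_j<\epsilon^2$.
For a small index and $v\in E_x$, \eqref{eq:criterion} gives
$|\vartheta_jh_j'\cdot v|\le\epsilon|\vartheta_j|\sqrt{h_j(x)}\le\epsilon$.
For the other indices put $\ell_j=(1-\epsilon)h_j$ and $\theta_j=\vartheta_j$.
Then $\ell_j(x)\ge\frac12\epsilon^2\eta(x)$ by \eqref{eq:eta}.
Add one more function, equal to $1-\sum_j\ell_j\ge\epsilon$, and give it the coefficient $\theta=0$. We have
\[
	\xi-\xi^*=\epsilon\xi+(1-\epsilon)\sum_{j\text{ small}}\vartheta_jh_j'\ \in\ (2d+2)\epsilon\,S_x.
\]
It remains to subtract the mean $\sum_j\theta_j\ell_j(x)$ from every $\theta_j$.
This does not change $\xi^*$, since $\sum_j\ell_j'=0$, and it does not increase $\sum_j\theta_j^2\ell_j(x)$.
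\end{proof}

We now construct the polynomials. Fix $\ell_j$ and $\theta_j$ as in Lemma \ref{lem:partition}. The map
\[
	\omega(y)=\big(\sqrt{\ell_1(y)},\dots,\sqrt{\ell_m(y)}\big)
\]
sends $\oD$ into the unit sphere of $\R^m$. Put $A=\omega(x)$ and $B=(\theta_1A_1,\dots,\theta_mA_m)$. Then
\begin{equation}\label{eq:AB}
	|A|=1,\qquad A\cdot B=0,\qquad|B|\le1,\qquad\rho:=\min_jA_j\ge\epsilon\sqrt{\eta(x)/2}.
\end{equation}
In particular, $|(A+iB)\cdot w|\le1$ for every unit vector $w\in\R^m$.
For $k\ge1$ let $\phi_k$ be the even polynomial of degree $2k-2$ defined by
$\phi_k(\cos s)=\big(\sin ks/(k\sin s)\big)^2$. If $s\in[0,\pi/2]$ is the angle between $w$ and the nearer
of the points $\pm A$, then $\sin s\ge\dist(w,\pm A)/\sqrt2$. Hence
\begin{equation}\label{eq:Fejer}
	0\le\phi_k(A\cdot w)\le\min\Big\{1,\ \frac2{k^2\,\dist(w,\pm A)^2}\Big\}.
\end{equation}
Also, $\phi_k(\cos s)\ge(\sin ks/ks)^2$, which tends to $1$ as $ks\to0$. For integers $l\ge0$ and $k\ge1$ set
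\begin{equation}\label{eq:P}
	Q(w)=\big((A+iB)\cdot w\big)^{2l}\phi_k(A\cdot w),\qquad
	P_{l,k}(y)=\frac12\sum_{\sigma\in\{\pm1\}^m}Q\big(\sigma\omega(y)\big),
\end{equation}
where $\sigma$ acts by changing the signs of the coordinates.
The polynomial $\sum_\sigma Q(\sigma w)$ is even in each variable and has degree at most $2(l+k-1)$.
Since $\omega_j^2=\ell_j$ is affine, it follows that $P_{l,k}\in\Pcal_{l+k-1}$.

The two constant sign vectors together contribute $Q(\omega(y))$. For any other $\sigma$, the point
$\sigma\omega(y)$ has a nonpositive and a nonnegative coordinate, so its distance from both $A$ and $-A$ is at
least $\rho$. By \eqref{eq:Fejer},
\begin{equation}\label{eq:reflections}
	\big|P_{l,k}(y)-Q(\omega(y))\big|\le\frac{2^m}{(k\rho)^2},\qquad y\in\oD.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:wave}]
Choose $\epsilon\le1/2$ with $(2d+2)\epsilon R\le\delta/2$, so that
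$|(\xi-\xi^*)\cdot u|\le\delta/2$ for $u\in RE_x$.
Put $\nu=n\rho$. By \eqref{eq:AB} we have $n\ge\nu\ge\epsilon\sqrt{L/2}$.
In this proof, $o(1)$ denotes a quantity that tends to $0$ as $\nu\to\infty$, at a rate depending only on $d$ and $R$.
Take $k=\lceil n/\sqrt\nu\,\rceil$ and $l=n-k$. Then $k/n\le2/\sqrt\nu$ and $k\rho\ge\sqrt\nu$.
For $\nu\ge4$ we have $l\ge0$ and $P_{l,k}\in\Pcal_n$, and \eqref{eq:reflections} gives
\begin{equation}\label{eq:main-term}
	P_{l,k}=Q\circ\omega+o(1),\qquad|P_{l,k}|\le1+o(1)\qquad\text{on }\oD.
\end{equation}

Let $u\in RE_x$ and $y=x+u/n$. If $L\ge R^2$, then $y\in\oD$ by Lemma \ref{lem:elem}(a).
Put $z_j=\ell_j'\cdot u/(nA_j)$. Then $|z|\le R/n$ by \eqref{eq:Fisher}, and
\[
	\omega_j(y)=A_j\sqrt{1+z_j/A_j},\qquad A\cdot z=0,\qquad B\cdot z=\xi^*\cdot u/n.
\]
Since $|\sqrt{1+t}-1-t/2|\le t^2/2$ for $t\ge-1$, we get
\[
	\Big|\omega(y)-A-\frac z2\Big|\le\frac{|z|^2}{2\rho}\le\frac{R^2}{2n\nu}.
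\]
Consequently,
\[
	(A+iB)\cdot\omega(y)=1+\frac{i\,\xi^*\cdot u}{2n}+\frac{o(1)}n,\qquad k\,|\omega(y)-A|=o(1).
\]
As $|\xi^*\cdot u|\le R$ and $l/n=1+o(1)$, it follows that $Q(\omega(y))=e^{i\xi^*\cdot u}+o(1)$.
By \eqref{eq:main-term}, the polynomial $P=P_{l,k}/\max\{1,\sup_D|P_{l,k}|\}$ has the required properties
when $L$ is large enough.
\end{proof}

\begin{remark}\label{rem:stationary}
Let $\gamma_{a,v}$ be an inscribed ellipse which is extremal for $\xi$, in the sense that $\xi\cdot v=-1$.
Every term in \eqref{eq:certificate} then vanishes, so $\lambda_j'$ is an inner normal to $D$ at
$\gamma_{a,v}(t_j)$. Thus $\sum_j(1-\cos t_j)\lambda_j'\,\delta_{t_j}$ is a positive weight times the normal
field along the ellipse. By \eqref{eq:moments} its mean is zero, so its Herglotz integral is a holomorphic map
on the unit disc which vanishes at the origin. The origin is the pole of the complexified ellipse,
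obtained by putting $\zeta=e^{it}$ in \eqref{eq:ellipse}. This is the analogue of the stationarity condition in
\cite[Sect.\ 3]{FK}, where the curve is a circle on the sphere and the weight is $|1+\bar a\zeta|^2$.
There the weight certifies an inequality. Here it also supplies the polynomials \eqref{eq:P}.

By \eqref{eq:exact} and the Cauchy--Schwarz inequality, equality is attained in \eqref{eq:Fisher}.
So $\beta$ is the largest pullback of the Fisher metric under affine maps of $D$ to simplices.
Related ideas are known. Complexified ellipses are the leaves of the Monge--Amp\`ere foliation of the
Siciak extremal function \cite{BLM}, and Ma'u \cite{Mau} reduced the extremal function of a polytope to
circumscribed simplices and strips. The passage from the simplex to the sphere by square roots is classical.
\end{remark}

\section{Proof of Theorem \ref{th:order}}\label{sec:order}

The upper bound comes from averaging $d$ inscribed ellipses.

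\begin{lemma}\label{lem:upper}
For $x\in D$ and $n\ge1$ we have $K_n(x,x)\le C(d)\,n^d/|E_x|$.
\end{lemma}

\begin{proof}
Choose $v_1,\dots,v_d\in E_x$ for which $\Delta=|\det(v_1,\dots,v_d)|$ is maximal. By Cramer's rule,
every point of $E_x$ is a linear combination of them with coefficients in $[-1,1]$, so $|E_x|\le2^d\Delta$.
Let $\gamma_i$ be an inscribed ellipse through $x$ with velocity $v_i$, and define
\[
	\Gamma:(\R/2\pi\mathbb Z)^d\to\oD,\qquad\Gamma(t)=\frac1d\sum_{i=1}^d\gamma_i(t_i).
\]
Its Jacobian $J$ is a trigonometric polynomial of degree at most one in each variable, and
$|J(0)|=d^{-d}\Delta$. The equation $\Gamma(t)=y$ amounts to $d$ linear and $d$ quadratic equations in the $2d$
unknowns $\cos t_i,\sin t_i$. By B\'ezout's theorem it has at most $2^d$ solutions with $J(t)\ne0$.

For $p\in\Pcal_n$, the function $T=|p\circ\Gamma|^2J$ is a trigonometric polynomial of degree at most $2n+1$
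in each variable. Estimating each Fourier coefficient by the mean of $|T|$, and then using the area formula, we get
\[
	d^{-d}\Delta\,|p(x)|^2=|T(0)|\le\Big(\frac{4n+3}{2\pi}\Big)^d\int|T|\,dt
	\le\Big(\frac{4n+3}{\pi}\Big)^d\int_D|p|^2\,dy.\qedhere
\]
\end{proof}

For the lower bound we use the polynomials \eqref{eq:P} with $l=0$.

\begin{lemma}\label{lem:needle}
Let $c>0$, and let $k\ge1$ be an integer with $k^2\eta(x)\ge c$. There is a polynomial
$N\in\Pcal_{d^2(k-1)}$ such that $N(x)=1$ and
\[
	0\le N(y)\le\min\Big\{1+\frac C{k^2\eta(x)},\ \frac C{(1+k\beta(x,y-x))^d}\Big\},\qquad y\in\oD,
\]
where $C$ depends only on $d$ and $c$.
\end{lemma}

\begin{proof}
Let $\xi\in S_x$, apply Lemma \ref{lem:partition} with $\epsilon=1/(4d(d+1))$, and put
$N_\xi=P_{0,k}/P_{0,k}(x)$. All terms in \eqref{eq:P} are nonnegative when $l=0$, so $P_{0,k}(x)\ge1$.
By \eqref{eq:AB} and \eqref{eq:reflections} we have $0\le N_\xi\le1+C/(k^2\eta(x))$ on $\oD$.

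Let $y\in\oD$, $\omega=\omega(y)$ and $h=|\omega-A|$. Both $\omega$ and $A$ have nonnegative coordinates, so
$\dist(\sigma\omega,\pm A)\ge h$ for every $\sigma$. By \eqref{eq:Fejer}, $N_\xi(y)\le C/(1+k^2h^2)$.
On the other hand,
\[
	|\xi^*\cdot(y-x)|=\Big|\sum_jB_j(\omega_j-A_j)\Big(2+\frac{\omega_j-A_j}{A_j}\Big)\Big|
	\le h\Big(2+\frac h\rho\Big).
\]
Since $k\rho\ge\epsilon\sqrt{c/2}$, this gives $k|\xi^*\cdot(y-x)|\le C(1+k^2h^2)$. Therefore
\[
	N_\xi(y)\le\frac C{1+k|\xi^*\cdot(y-x)|}.
\]

Now choose $\xi_1,\dots,\xi_d\in S_x$ with maximal $|\det(\xi_1,\dots,\xi_d)|$.
By Cramer's rule, $\beta(x,v)\le d\max_i|\xi_i\cdot v|$ for all $v$.
Our choice of $\epsilon$ gives $|(\xi_i-\xi_i^*)\cdot v|\le\beta(x,v)/(2d)$, and hence
$\beta(x,v)\le2d\max_i|\xi_i^*\cdot v|$. The polynomial $N=(N_{\xi_1}\cdots N_{\xi_d})^d$ satisfies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:order}]
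Assume that $x_*=0$. The centroid satisfies $\eta(x_*)\ge1/(d+1)$ by the Minkowski--Radon inequality
(see \cite{Schneider}). Lemma \ref{lem:elem}(b) then gives $\eta(x_n)\ge1/(2(d+1)n^2)$.
Apply Lemma \ref{lem:needle} at the point $x_n$ with $k=\lceil n/d^2\rceil$. We obtain $N\in\Pcal_n$ with
$N(x_n)=1$ and
\[
	\int_DN^2\,dy\le C\int_{\R^d}\frac{dv}{(1+k\beta(x_n,v))^{2d}}\le C'\,\frac{|E_{x_n}|}{n^d}.
\]
Together with \eqref{eq:extremal} and Lemma \ref{lem:upper}, this proves the theorem with
$K_n(x_n,x_n)$ in place of $K_n(x,x)$.

We have $x=rx_n$ with $1<r\le1+n^{-2}$. So $r^{-d}K_n(x_n,x_n)$ is the value at $(x,x)$ of the kernel of $rD$.
It remains to compare the norms of $L^2(D)$ and $L^2(rD)$ on $\Pcal_n$.
For $p\in\Pcal_n$ the function $G(s)=\int_{sD}|p|^2dy$ is an increasing polynomial in $s\ge0$
of degree at most $2n+d$, with $G(0)=0$. By the extremal property of the Chebyshev polynomial $T_{2n+d}$,
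\[
	G(1)\le G(r)\le T_{2n+d}(1+2n^{-2})\,G(1)\le e^{2d+4}\,G(1).\qedhere
\]
\end{proof}

Since $|E_{x_n}|\ge(\eta(x_n)/2)^{d/2}|D|$ by Lemma \ref{lem:elem}(a), we also recover the bound
\begin{equation}\label{eq:Nikolskii}
	|K_n(x,y)|\le C(d)\,n^{2d}/|D|,\qquad x,y\in\oD.
\end{equation}

\section{Proof of Theorems \ref{th:univ} and \ref{th:regular}}\label{sec:univ}

For a symmetric convex body $S\subset\R^d$, let $\PW_S$ be the space of continuous functions in $L^2(\R^d)$
whose Fourier transform is supported in $S$. Its reproducing kernel is
\[
	H_S(u,u')=\frac1{(2\pi)^d}\int_Se^{i\xi\cdot(u-u')}\,d\xi.
\]
We pass to the limit by normal families, as Lubinsky \cite{Lub08} did in one variable.

In the next two lemmas, $D_j$ is a sequence of bounded convex domains containing $0$.
We write $E_j$, $S_j$ and $\eta_j$ for the corresponding objects at $x=0$, and we assume that
\begin{equation}\label{eq:sequence}
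	n_j^2\eta_j\to\infty,\qquad E_j\to E\ \text{ in the Hausdorff metric},
\end{equation}
where $E$ has nonempty interior. Then $S_j$ converges to the polar body $S$ of $E$.
By Lemma \ref{lem:elem}(a), every ball is contained in $\Omega_j=n_jD_j$ for large $j$. The space
\[
	V_j=\{u\mapsto p(u/n_j):p\in\Pcal_{n_j}\}\subset L^2(\Omega_j)
\]
has the reproducing kernel $H_j(u,u')=n_j^{-d}K_{n_j}(u/n_j,u'/n_j)$, where $K_{n_j}$ refers to $D_j$.

\begin{lemma}\label{lem:compact}
Let $f_j\in V_j$ and $M=\limsup\int_{\Omega_j}|f_j|^2du<\infty$. Then a subsequence of $f_j$ converges locally
uniformly to a function $f\in\PW_S$ with $\|f\|_2^2\le M$.
\end{lemma}

\begin{proof}
Fix $0<r<s<1$. By Lemmas \ref{lem:elem}(b) and \ref{lem:upper}, there is a constant $C_s$ such that
$|f_j|\le C_s$ on $s\overline\Omega_j$ for all $j$. Let $v_j\in E_j$, and let $\gamma_j=\gamma_{a_j,v_j}$ be an
inscribed ellipse in $D_j$ through $0$. For $u\in(s-r)\overline\Omega_j$ put
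\[
	g_j(\tau)=f_j\big(u+rn_j\gamma_j(\tau/n_j)\big),\qquad\tau\in\R.
\]
By convexity the argument of $f_j$ stays in $s\overline\Omega_j$. So $g_j$ is bounded by $C_s$, and it is a finite
sum of exponentials with frequencies in $[-1,1]$. Bernstein's inequality for trigonometric polynomials gives
$r|v_j\cdot\nabla f_j(u)|=|g_j'(0)|\le C_s$. The sets $E_j$ contain a fixed ball, so the functions $f_j$ are
uniformly Lipschitz on compact sets. Pass to a subsequence converging locally uniformly to a function $f$.
Fatou's lemma gives $\|f\|_2^2\le M$.

Let $v\in E$ and choose $v_j\to v$. Since $2a_j\in\oD_j$, Lemma \ref{lem:elem}(a) gives
$|a_j|=O(\eta_j^{-1/2})=o(n_j)$. Hence $n_j\gamma_j(\tau/n_j)\to\tau v$, and
$g_j(\tau)\to f(u+r\tau v)$ boundedly for every $u\in\R^d$. Let $\psi$ be a Schwartz function on $\R$ whose Fourier
transform vanishes exactly on $[-1,1]$. Then $\int g_j\psi\,d\tau=0$, and in the limit
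\[
	\int_\R f(u+r\tau v)\,\psi(\tau)\,d\tau=0\qquad\text{for all }u\in\R^d.
\]
Taking the Fourier transform in $u$, we see that $\hat f(\xi)=0$ almost everywhere on the set $r|\xi\cdot v|>1$.
Letting $r\to1$, and letting $v$ run through a countable dense subset of $E$, we obtain $f\in\PW_S$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Under the assumptions \eqref{eq:sequence} we have $H_j(0,0)\to(2\pi)^{-d}|S|$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:compact} to the functions $H_j(\cdot,0)/H_j(0,0)^{1/2}$, which have norm one.
Since $|f(0)|^2\le H_S(0,0)\|f\|_2^2$ for $f\in\PW_S$, we get $\limsup H_j(0,0)\le(2\pi)^{-d}|S|$.

For the opposite inequality, fix $0<\epsilon<1/2$ and put $S'=(1-2\epsilon)S$. The function
\[
	f(u)=\int_{S'}e^{i\xi\cdot u}\,d\xi
\]
satisfies $\|f\|_2^2=(2\pi)^d|S'|$. Let $T(u)=\sum_qc_qe^{i\xi_q\cdot u}$ be a Riemann sum for this integral,
with $\xi_q\in S'$, $c_q>0$ and $\sum_qc_q=|S'|$. Set $n_j'=\lfloor(1-\epsilon)n_j\rfloor$.
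For large $j$ the vectors $(n_j/n_j')\xi_q$ lie in $S_j$. Apply Theorem \ref{th:wave} to each of them in
degree $n_j'$, letting $R\to\infty$ and $\delta\to0$ slowly with $j$, and form the linear combination with
the coefficients $c_q$. This gives polynomials $P_j\in\Pcal_{n_j'}$ such that
\[
	|P_j|\le|S'|\ \text{ on }D_j,\qquad P_j(u/n_j)\to T(u)\ \text{ for every }u\in\R^d.
\]
Let $N_j$ be the polynomial given by Lemma \ref{lem:needle} for $k=\lceil\epsilon n_j/d^2\rceil$.
Its degree is at most $\epsilon n_j$, so $N_jP_j\in\Pcal_{n_j}$. On $\Omega_j$ we have
\[
	0\le N_j(u/n_j)\le(1+o(1))\,W(u),\qquad W(u)=\min\big\{1,\,C(1+\epsilon|u|)^{-d}\big\},
\]
where $W\in L^2(\R^d)$ does not depend on $j$ or $T$. The value of $N_jP_j$ at $0$ tends to $T(0)=|S'|$.
By \eqref{eq:extremal} and dominated convergence,
\[
	\liminf_{j\to\infty}H_j(0,0)\ge\frac{|S'|^2}{\int W^2|T|^2\,du}.
\]
As the Riemann sums are refined, $T$ converges boundedly to $f$. The denominator then tends to
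$\int W^2|f|^2du\le(2\pi)^d|S'|$. So the lower limit is at least $(2\pi)^{-d}|S'|$, and we let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:univ}]
The inequality \eqref{eq:univ} is invariant under affine maps. By John's theorem we may assume that $x=0$
and that $E_x$ lies between the balls of radii $1$ and $\sqrt d$. By the Blaschke selection theorem, any sequence
of counterexamples with $L\to\infty$ has a subsequence satisfying \eqref{eq:sequence}.
So it suffices to prove that, under \eqref{eq:sequence},
\begin{equation}\label{eq:goal}
	H_j(\cdot,u_j)\to H_S(\cdot,u)\ \text{ locally uniformly whenever }u_j\to u.
\end{equation}
In the same way, Lemma \ref{lem:diagonal} shows that
\begin{equation}\label{eq:diagonal}
	\frac{(2\pi)^dK_n(y,y)}{n^d|S_y|}\to1\quad\text{as }n^2\eta(y)\to\infty,\ \text{ uniformly in $D$ and $y\in D$}.
\end{equation}

Put $y_j=u_j/n_j$. There are numbers $s_j\to0$, $s_j>0$, such that $\pm y_j\in s_j\oD_j$.
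The origin divides the segment from $y_j$ to $-y_j/s_j\in\oD_j$ in the ratio $s_j:1$.
Applying Lemma \ref{lem:elem}(b) once at $0$ and once at $y_j$, we get
\[
	(1-s_j)E_j\subset E_{y_j}\subset(1+s_j)E_j,\qquad\eta(y_j)\ge(1-s_j)\eta_j.
\]
Hence \eqref{eq:diagonal} gives $H_j(u_j,u_j)\to H_S(u,u)$.

The function $H_j(\cdot,u_j)$ has squared norm $H_j(u_j,u_j)$. By Lemma \ref{lem:compact}, every subsequence
has a further subsequence converging locally uniformly to some $g\in\PW_S$ with $\|g\|_2^2\le H_S(u,u)=g(u)$.
Then
\begin{equation}\label{eq:identify}
	\|g-H_S(\cdot,u)\|_2^2=\|g\|_2^2-2g(u)+H_S(u,u)\le0.
\end{equation}
Thus $g=H_S(\cdot,u)$, which proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regular}]
We use the localization by fast decreasing polynomials from \cite{MNT,KL}.
Assume that $x=0$ and $w(0)=1$, and write $S=S_0$. For $0<\epsilon<1$ the polynomial
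\[
	q_n(y)=\big(1-|y|^2/(\diam\,D)^2\big)^{\lfloor\epsilon n/2\rfloor}
\]
has degree at most $\epsilon n$, and $0\le q_n\le1$ on $\oD$. It is exponentially small in $n$ on $\oD$ outside any
neighbourhood of $0$, and $q_n(u/n)\to1$ locally uniformly.

Let $p_n\in\Pcal_n$ and $M=\limsup n^d\int|p_n|^2d\mu<\infty$. Regularity gives $\sup_D|p_n|\le e^{o(n)}$.
Since $w$ is continuous at $0$, it follows that $\limsup n^d\int_D|p_nq_n|^2dy\le M$.
Apply Lemma \ref{lem:compact} to $p_nq_n$, with $D_j=D$ and degrees $\lfloor(1+\epsilon)n\rfloor$.
A subsequence of $p_n(u/n)$ then converges locally uniformly to a function $f\in\PW_{(1+\epsilon)S}$ with
$\|f\|_2^2\le M$. Repeating this along that subsequence for smaller $\epsilon$ shows that $f\in\PW_S$.
So the conclusion of Lemma \ref{lem:compact} holds for $\mu$. In particular, for $u_n\to u$ and $y_n=u_n/n$ we have
\[
	\limsup n^{-d}K_n^\mu(y_n,y_n)\le H_S(u,u).
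\]

Now let $n'=\lfloor(1-\epsilon)n\rfloor$ and $p=q_nK_{n'}(\cdot,y_n)\in\Pcal_n$.
By \eqref{eq:Nikolskii}, $p$ is exponentially small on $\oD$ outside any neighbourhood of $0$. Hence
\[
	\int|p|^2d\mu\le(1+o(1))K_{n'}(y_n,y_n),\qquad p(y_n)=(1+o(1))K_{n'}(y_n,y_n).
\]
By Theorem \ref{th:univ}, $\liminf n^{-d}K_n^\mu(y_n,y_n)\ge(1-\epsilon)^dH_S(u,u)$.
Letting $\epsilon\to0$ we obtain $n^{-d}K_n^\mu(y_n,y_n)\to H_S(u,u)$.
The proof is completed by the argument leading to \eqref{eq:identify}.
\end{proof}

The following example shows that the condition $n^2\eta(x)\to\infty$ is needed already in one variable.

\begin{example}\label{ex:edge}
Let $D=(-1,1)$ and $x=\cos(s/n)$ with $s>0$ fixed. Then $n^2\eta(x)\to s^2/4$ and $|S_x|=2/\sqrt{1-x^2}$.
The Mehler--Heine formula for Legendre polynomials \cite{Szego} gives
\[
	\frac{2\pi K_n(x,x)}{n|S_x|}\ \longrightarrow\ \frac{\pi s}2\big(J_0(s)^2+J_1(s)^2\big),
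\]
where $J_0$ and $J_1$ are Bessel functions. The limit is a nonconstant entire function of $s$,
so it differs from $1$ for arbitrarily large values of $s$.
\end{example}

We have not obtained a rate of convergence in Theorem \ref{th:univ}.
When $n^2\eta(x)$ stays bounded, we know only the order of magnitude given by Theorem \ref{th:order}.

\begin{problem}
Find the scaling limit of $K_n$ at a boundary point of a smooth strongly convex domain.
Is it a Bessel type kernel determined by the inscribed ellipses through that point?
\end{problem}

\section{The sharp Bernstein inequality on convex domains}\label{sec:Bernstein}

Let $p\in\Pcal_n$ be real, with $|p|\le1$ on $D$. The Bernstein--Szeg\H o inequality on inscribed ellipses gives
\begin{equation}\label{eq:Bernstein}
	|v\cdot\nabla p(x)|\le n\,\beta(x,v)\sqrt{1-p(x)^2},\qquad x\in D,\ v\in\R^d.
\end{equation}
This method is due to Sarantopoulos \cite{Sar}. Baran \cite{Baran} derived an estimate from pluripotential theory,
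and the two estimates coincide by \cite{BLMR}. The inequality \eqref{eq:Bernstein} is known to be sharp on symmetric
domains. Whether it is sharp on all convex domains is one of the questions discussed in \cite{BLMR,Revesz}.
We show that it is.

\begin{theorem}\label{th:Bernstein}
For every $\delta>0$ there is $L=L(d,\delta)$ such that, if $x\in D$, $v\in\R^d$ and $n^2\eta(x)\ge L$,
then some real polynomial $p\in\Pcal_n$ with $|p|\le1$ on $D$ satisfies
\[
	v\cdot\nabla p(x)\ge(1-\delta)\,n\,\beta(x,v).
\]
\end{theorem}

\begin{proof}
Assume that $\beta(x,v)=1$. Choose an inscribed ellipse $\gamma=\gamma_{a,v}$ and a vector $\xi\in S_x$ with
$\xi\cdot v=1$. Fix $\tau\in(0,1)$ such that $(\sin\tau)/\tau-\tau/2>1-\delta$.
Lemma \ref{lem:elem}(a) gives $\beta(x,a)\le(2\eta(x))^{-1/2}$. So the vector $u=n(\gamma(\tau/n)-x)$ satisfies
\[
	\beta(x,u-\tau v)\le\frac{\beta(x,a)}{2n}+\frac1{6n^2}\le\frac1{n\sqrt{\eta(x)}}.
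\]
Let $P$ be given by Theorem \ref{th:wave} with $R=2$ and a small error.
Put $p=\operatorname{Im}P$ and $g(s)=p(\gamma(s/n))$.
Taking the error small and $L$ large, we make $g(0)$ and $g(\tau)-\sin\tau$ as small as we wish.
Bernstein's inequality for trigonometric polynomials gives $|g''|\le1$. By Taylor's formula,
\[
	\frac{v\cdot\nabla p(x)}n=g'(0)\ge\frac{g(\tau)-g(0)}\tau-\frac\tau2\ge1-\delta.\qedhere
\]
\end{proof}

Let $w(D)$ be the minimal width of $D$, and let $\alpha(x)=1-2\eta(x)$ be its generalized Minkowski functional.
For real $p\in\Pcal_n$ with $|p|\le1$ on $D$, Kro\'o and R\'ev\'esz \cite{KR} proved that
\begin{equation}\label{eq:KR}
	|\nabla p(x)|\le\frac{2n\sqrt{1-p(x)^2}}{w(D)\sqrt{1-\alpha(x)}}.
\end{equation}
R\'ev\'esz and Sarantopoulos \cite{RS} conjectured that $1-\alpha(x)$ can be replaced by $1-\alpha(x)^2$,
as it can on symmetric domains. Milev and R\'ev\'esz \cite{MR} found that inscribed ellipses do not yield
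this bound on a triangle. By Theorem \ref{th:Bernstein}, the bound itself is false.

\begin{example}\label{ex:triangle}
Let $D$ be the triangle with vertices $(\pm\frac12,0)$ and $(0,h)$, where $h\ge\sqrt3/2$.
Then $w(D)=h/\sqrt{h^2+1/4}$. Let $v=(1,0)$, and let $x$ have barycentric coordinates $(s,s,1-2s)$ with
$0<s\le1/3$, the last coordinate belonging to the vertex $(0,h)$.
Every $\ell\in\Lcal$ is a nonnegative combination of the barycentric coordinates, so $\eta(x)=s$.
Applying \eqref{eq:Fisher} to these coordinates gives $\beta(x,v)\ge\sqrt{2/s}$.
By Theorem \ref{th:Bernstein}, there are real polynomials $p_n\in\Pcal_n$, bounded by $1$ on $D$, such that
\[
	\liminf_{n\to\infty}\frac{|\nabla p_n(x)|}n\ge\sqrt{\frac2s}=\frac2{\sqrt{1-\alpha(x)}}.
\]
Since $w(D)\to1$ as $h\to\infty$, the inequality \eqref{eq:KR} is optimal for every value $\alpha(x)\in[1/3,1)$.
The conjectured bound is exceeded by the factor $w(D)\sqrt{2(1-s)}$, which can be arbitrarily close to $\sqrt2$.
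For the equilateral triangle this factor equals $\sqrt{3(1-s)/2}$, and it exceeds $1$ for every $s<1/3$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AMO} J.~Antezana, J.~Marzo, and J.~Ortega-Cerd\`a.
Necessary conditions for interpolation by multivariate polynomials.
{\em Comput. Methods Funct. Theory} 21 (2021), 831--849.

\bibitem{Baran} M.~Baran.
Complex equilibrium measure and Bernstein type theorems for compact sets in $\R^n$.
{\em Proc. Amer. Math. Soc.} 123 (1995), 485--494.

\bibitem{BBW} R.~Berman, S.~Boucksom, and D.~Witt Nystr\"om.
Fekete points and convergence towards equilibrium measures on complex manifolds.
{\em Acta Math.} 207 (2011), 1--27.

\bibitem{BO} R.~Berman and J.~Ortega-Cerd\`a.
Sampling of real multivariate polynomials and pluripotential theory.
{\em Amer. J. Math.} 140 (2018), 789--820.

\bibitem{Bos} L.~Bos.
Asymptotics for the Christoffel function for Jacobi like weights on a ball in $\R^m$.
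{\em New Zealand J. Math.} 23 (1994), 99--109.

\bibitem{BLM} D.~Burns, N.~Levenberg, and S.~Ma'u.
Pluripotential theory for convex bodies in $\R^N$.
{\em Math. Z.} 250 (2005), 91--111.

\bibitem{BLMR} D.~Burns, N.~Levenberg, S.~Ma'u, and Sz.~R\'ev\'esz.
Monge--Amp\`ere measures for convex bodies and Bernstein--Markov type inequalities.
{\em Trans. Amer. Math. Soc.} 362 (2010), 6325--6340.

\bibitem{DP} F.~Dai and A.~Prymak.
Optimal polynomial meshes exist on any multivariate convex domain.
{\em Found. Comput. Math.} 24 (2024), 989--1018.

\bibitem{FK} F.~Forstneri\v c and D.~Kalaj.
Schwarz--Pick lemma for harmonic maps which are conformal at a point.
{\em Anal. PDE} 17 (2024), 981--1003.

\bibitem{KL} A.~Kro\'o and D.~S. Lubinsky.
Christoffel functions and universality in the bulk for multivariate orthogonal polynomials.
{\em Canad. J. Math.} 65 (2013), 600--620.

\bibitem{KR} A.~Kro\'o and Sz.~R\'ev\'esz.
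On Bernstein and Markov-type inequalities for multivariate polynomials on convex bodies.
{\em J. Approx. Theory} 99 (1999), 134--152.

\bibitem{LPP} J.~B. Lasserre, E.~Pauwels, and M.~Putinar.
{\em The Christoffel--Darboux kernel for data analysis}.
Cambridge University Press, 2022.

\bibitem{Lempert} L.~Lempert.
La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule.
{\em Bull. Soc. Math. France} 109 (1981), 427--474.

\bibitem{Lub08} D.~S. Lubinsky.
Universality limits in the bulk for arbitrary measures on compact sets.
{\em J. Anal. Math.} 106 (2008), 373--394.

\bibitem{Lub09} D.~S. Lubinsky.
A new approach to universality limits involving orthogonal polynomials.
{\em Ann. of Math.} 170 (2009), 915--939.

\bibitem{MNT} A.~M\'at\'e, P.~Nevai, and V.~Totik.
Szeg\H o's extremum problem on the unit circle.
{\em Ann. of Math.} 134 (1991), 433--453.

\bibitem{Mau} S.~Ma'u.
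The extremal function of a real convex polytope. Preprint, 2019.

\bibitem{MR} L.~B. Milev and Sz.~R\'ev\'esz.
Bernstein's inequality for multivariate polynomials on the standard simplex.
{\em J. Inequal. Appl.} 2005, 145--163.

\bibitem{Prymak} A.~Prymak.
Geometric computation of Christoffel functions on planar convex domains.
{\em J. Approx. Theory} 268 (2021), 105603.

\bibitem{Revesz} Sz.~R\'ev\'esz.
Inequalities for multivariate polynomials.
{\em Annals of the Marie Curie Fellowships} 4 (2006).

\bibitem{RS} Sz.~R\'ev\'esz and Y.~Sarantopoulos.
A generalized Minkowski functional with applications in approximation theory.
{\em J. Convex Anal.} 11 (2004), 303--334.

\bibitem{Sar} Y.~Sarantopoulos.
Bounds on the derivatives of polynomials on Banach spaces.
{\em Math. Proc. Cambridge Philos. Soc.} 110 (1991), 307--312.

\bibitem{Schneider} R.~Schneider.
{\em Convex bodies: the Brunn--Minkowski theory}, 2nd ed.
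Cambridge University Press, 2014.

\bibitem{Szego} G.~Szeg\H o.
{\em Orthogonal polynomials}, 4th ed. American Mathematical Society, 1975.

\bibitem{Totik} V.~Totik.
Asymptotics for Christoffel functions for general measures on the real line.
{\em J. Anal. Math.} 81 (2000), 283--303.

\bibitem{Xu95} Y.~Xu.
Christoffel functions and Fourier series for multivariate orthogonal polynomials.
{\em J. Approx. Theory} 82 (1995), 205--239.

\bibitem{Xu96} Y.~Xu.
Asymptotics for orthogonal polynomials and Christoffel functions on a ball.
{\em Methods Appl. Anal.} 3 (1996), 257--272.

\end{thebibliography}

\end{document}
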